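\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\uu}{\mathbf u}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}

\title{One-dimensional quasiperiodic media -- The exact range of the limiting absorption principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

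\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional Helmholtz equation with quasiperiodic coefficients of order two. Amenoagbadji, Fliss and Joly proved the limiting absorption principle at frequencies which they call regular. These are defined by two implicit hypotheses, and their description was left open. We show that, for a frequency in the spectrum, the following are equivalent: the principle holds for every phase of the medium; the frequency is regular; the solutions of the homogeneous equation are bounded; they are quasiperiodic; the complement of the absolutely continuous spectrum satisfies a Dini condition at this point. No arithmetic condition is put on the frequency. The coefficients need only be of class $C^r$ with $r>\mm(\delta)-1$, where $\mm(\delta)$ is the irrationality measure of the cut direction, and this threshold cannot be lowered. As a consequence, we prove the conjecture of these authors on intervals of absolutely continuous spectrum, and we show that the principle fails generically where the spectrum is a Cantor set.
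\end{abstract}

\section{Presentation}

\subsection{The model problem and the assumption on the medium}
Let $\mu_p,\rho_p$ be positive continuous functions on $\T^2=\R^2/\Z^2$, and let $\theta=(\delta,1)$ with $\delta$ irrational. Any irrational cut direction takes this form after rescaling the space variable. Each \emph{phase} $y\in\T^2$ defines a quasiperiodic medium
\[
\mu_y(x)=\mu_p(y+x\theta),\qquad \rho_y(x)=\rho_p(y+x\theta).
\]
A \emph{local perturbation} of it is a pair $(\mu,\rho)$ of functions, bounded above and below by positive constants, which equals $(\mu_y,\rho_y)$ outside a bounded interval. For a real frequency $\omega$, an absorption $\eps>0$ and a compactly supported $f\in L^2(\R)$, let $u_\eps\in H^1(\R)$ solve
\begin{equation}\label{eq:P}
-(\mu u_\eps')'-\rho\,(\omega^2+i\eps)\,u_\eps=f\quad\text{in }\R.
\end{equation}
We write $E=\omega^2$ throughout.

\begin{defi}
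The \emph{limiting absorption principle} (LAP) holds at the phase $y$ if, for $(\mu,\rho)=(\mu_y,\rho_y)$ and every such $f$, $u_\eps$ converges in $H^1_{\rm loc}(\R)$ as $\eps\to0$.
\end{defi}

The spectrum $\Sigma$ of $\mathcal A_y=-\rho_y^{-1}\frac{d}{dx}\mu_y\frac{d}{dx}$ does not depend on $y$ \cite[Section 4.1]{AFJ}. The principle is obvious for $E\notin\Sigma$. Our purpose is to decide for which $E\in\Sigma$ it holds.

Let $\mm(\delta)\in[2,\infty]$ be the irrationality measure of $\delta$, that is, the supremum of the $\nu$ such that $|\delta-p/q|\le q^{-\nu}$ for infinitely many rationals $p/q$.

\begin{assumption}\label{ass}
The functions $\mu_p,\rho_p$ belong to the H\"older class $C^r(\T^2)$ for some real $r>\mm(\delta)-1$.
\end{assumption}

In \cite{AFJ}, $r$ is an integer larger than $\mm(\delta)$. For almost every $\delta$, and for all algebraic ones, we thus ask for $C^r$ with $r>1$ instead of $C^3$.

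\subsection{A brief recap of regular frequencies}\label{sec:regular}
Fix an impedance $\zeta>0$ and set $R_\pm u=\mp\mu_yu'-i\zeta u$. For $y=(s,0)$, let $u_{s,\eps}\in H^1(\R_+)$ solve the unperturbed homogeneous equation \eqref{eq:P} with $R_+u_{s,\eps}(0)=1$. The propagation and scattering operators of \cite{AFJ} act on $1$-periodic functions by
\[
\mathcal P_\eps\varphi(s+\delta)=\varphi(s)\,R_+u_{s,\eps}(1),\qquad
\mathcal S_\eps\varphi(s+\delta)=\varphi(s)\,R_-u_{s,\eps}(1).
\]
An eigenpair $(\lambda_{0,\eps},\varphi_{0,\eps})$ of $\mathcal P_\eps$ is \emph{fundamental} if $\varphi_{0,\eps}$ is continuous, does not vanish, has winding number zero and equals $1$ at $0$. There is at most one, because the quotient of two such functions is an eigenfunction of the rotation by $\delta$. The left half-line is treated by changing $x$ into $-x$.

\begin{defi}[{\cite[Section 5.4]{AFJ}}]
The frequency $\omega$ is \emph{regular} if the following holds for both half-lines. Along a sequence $\eps\to0$, the fundamental eigenpair exists and $(\lambda_{0,\eps},\varphi_{0,\eps},\mathcal S_\eps\varphi_{0,\eps})$ converges uniformly to some $(\lambda_0,\varphi_0,\psi_0)$. Moreover, the flux density $Q_0=|\varphi_0|^2-|\lambda_0|^{-2}|\psi_0|^2$, which is a constant, is not zero.
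\end{defi}

The main result of Amenoagbadji, Fliss and Joly \cite{AFJ} is that $u_\eps$ converges, along this sequence, when $\omega$ is regular. They ask for a tractable description of the regular frequencies. They conjecture that an interval of purely absolutely continuous spectrum with a smooth enough density consists of regular frequencies, and they ask whether the absolutely continuous spectrum may contain other frequencies \cite[Sections 1.2 and 7]{AFJ}.

\subsection{Theoretical difficulties and earlier work}
For a fixed phase, the LAP holds at Lebesgue almost every frequency, because Herglotz functions have boundary values. This gives no information at a prescribed frequency. The same is true of Kotani's theory \cite{Ko}, which identifies
\[
\ZZ=\{t\in\R:\ \gamma(t)=0\}\subset\Sigma,
\]
where $\gamma$ is the Lyapunov exponent (Section \ref{sec:lyap}), as an essential support of the absolutely continuous spectrum. On an interval contained in $\ZZ$, the solutions are known to be bounded \cite{Ko,DCJ}.

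Regularity requires more, namely quasiperiodic Floquet modes. Their construction meets the small divisors $\xi+\pi k\cdot\theta$, $k\in\Z^2$, where $\xi$ is the rotation number at the frequency considered. For systems close to constant ones, the modes were obtained by Dinaburg and Sinai \cite{DS} and Eliasson \cite{El}; see \cite{Ch} for finite smoothness. The results closest to ours are those of Krikorian \cite{Kr} and of Fayad and Krikorian \cite{FK}: a $C^\infty$ system with Diophantine $\delta$ and bounded solutions has smooth Floquet modes, \emph{provided that $\xi$ is Diophantine with respect to $\delta$}. The almost everywhere theorems of \cite{AK,AF} also discard a set of rotation numbers. Almost reducibility \cite{El,HY,Av} needs no condition on $\xi$, but the changes of variables that it provides may diverge. A necessary and sufficient condition has to deal with every $\xi$, including those with infinitely many resonances.

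\subsection{Results of the work and outline}
The \emph{flux} of $Y\in\C^2$ is $Q(Y)=\Im(\overline{Y_1}Y_2)$. A \emph{Floquet mode} is a pair formed by $\xi\in\R$ and a continuous $\Psi:\T^2\to\C^2$ with $Q(\Psi)=1$ such that, for every $y$, the formula $(u,\mu_yu')^\top(x)=e^{i\xi x}\Psi(y+x\theta)$ defines a solution of
\begin{equation}\label{eq:hom}
-(\mu_yu')'=E\rho_yu\quad\text{in }\R.
\end{equation}

\begin{thm}\label{thm:main}
Under Assumption \ref{ass}, for every $E=\omega^2\in\Sigma$ the following are equivalent.
\begin{enumerate}
\item[(i)] The LAP holds at every phase.
\item[(ii)] There is a non-meagre set of phases at which, for the unperturbed medium and every $f$, $u_\eps$ stays bounded in $L^2_{\rm loc}(\R)$ as $\eps\to0$.
\item[(iii)] The frequency $\omega$ is regular.
\item[(iv)] For one phase, all the solutions of \eqref{eq:hom} are bounded.
\item[(v)] There exists a Floquet mode.
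\item[(vi)] $\displaystyle\int_{(E-1,E+1)\setminus\ZZ}\frac{dt}{|t-E|}<\infty$.
\end{enumerate}
In this case the mode can be chosen so that, for every phase, every local perturbation and every $f$, the whole family $u_\eps$ converges in $H^1_{\rm loc}(\R)$ to the unique solution of \eqref{eq:P} with $\eps=0$ which is a multiple of $e^{i\xi x}\Psi_1(y+x\theta)$ near $+\infty$ and of its conjugate near $-\infty$.
\end{thm}

Two sufficient conditions require neither smoothness nor arithmetic.

\begin{thm}\label{thm:soft}
Let $\mu_p,\rho_p$ be merely continuous and let $\delta$ be any irrational number. If $\gamma(E+i\eps)=O(\eps)$, the LAP holds at almost every phase. If (vi) holds, the LAP holds at every phase. In both cases $u_\eps$ also converges for all local perturbations.
\end{thm}

Part (a) of the next statement is the conjecture of \cite{AFJ}. By the spectral measure we mean the trace of the matrix spectral measure.

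\begin{cor}\label{cor}
Suppose that Assumption \ref{ass} holds, and let $I$ be an open interval.
\begin{enumerate}
\item[(a)] Suppose that $I\subset\Sigma$ and that, for one phase, the spectral measure of $\mathcal A_y$ is absolutely continuous on $I$, with a density which is continuous or almost everywhere positive. Then every $\omega$ with $\omega^2\in I$ is regular.
\item[(b)] Suppose that $\Sigma\cap I$ is nowhere dense, whatever its spectral type. Then for $\omega^2$ in a dense $G_\delta$ subset of $\Sigma\cap I$, $\omega$ is not regular and the LAP fails for a residual set of phases.
\end{enumerate}
\end{cor}

\begin{thm}\label{thm:sharp}
Let $\delta$ be irrational and $0<r<\mm(\delta)-1$.
\begin{enumerate}
\item[(a)] There are $\mu_p,\rho_p\in C^r$ for which (iv) holds at $\omega=1$, while the LAP fails at the phase $0$.
\item[(b)] There are $\mu_p,\rho_p\in C^r$ for which the spectral measure on $(0,\infty)$ has a positive analytic density, while no frequency is regular.
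\end{enumerate}
If $\delta$ is a Liouville number, both examples can be taken $C^\infty$.
\end{thm}

Section \ref{sec:abs} gathers facts about the absorbing problem. Section \ref{sec:soft} proves Theorem \ref{thm:soft} and the implication (ii)$\Rightarrow$(iv), by adapting known spectral techniques. The main work is in Section \ref{sec:floquet}, which proves (iv)$\Rightarrow$(v), and in Section \ref{sec:lap}, which deduces (iii) and (vi). Theorem \ref{thm:sharp} is proved in Appendix \ref{app}.

\paragraph*{Notation used throughout the paper}
\begin{enumerate}
\item $\C_+$ is the open upper half-plane. We write $a\asymp b$ if $a/b$ lies between two positive constants.
\item $D=\theta\cdot\nabla$ is the derivative along the flow $y\mapsto y+x\theta$, $\partial_1=\partial/\partial y_1$, $e_k(y)=e^{2\pi ik\cdot y}$, and $\widehat F(k)=\int_{\T^2}F\,\overline{e_k}$.
\item A \emph{denominator} is the denominator $q$ of a convergent of $\delta$. The points $j\delta$, $0\le j<q$, are $2/q$-dense in $\R/\Z$, and
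\begin{equation}\label{eq:cf}
|k\cdot\theta|>1/(2q)\quad\text{if }k\ne0,\ |k_1|<q.
\end{equation}
\item Under Assumption \ref{ass}, we take $r\notin\Z$ and fix $\mm(\delta)-1<\tau<\nu<s<r$. Then $\tau>1$ and
\begin{equation}\label{eq:dioph}
|k\cdot\theta|\ge c\,(1+|k_1|)^{-\tau}\quad\text{for }k\ne0.
\end{equation}
\end{enumerate}

\section{The absorbing case}\label{sec:abs}

\subsection{Half-line solutions and Green's function}
With $Y=(u,\mu_yu')^\top$ and $z\in\C$ in place of $E$, equation \eqref{eq:hom} becomes
\[
Y'=A_z(y+x\theta)\,Y,\qquad A_z=\begin{pmatrix}0&1/\mu_p\\-z\rho_p&0\end{pmatrix}.
\]
We write $Y(x)=T_z(x,y)Y(0)$, and we denote by $\uu_z(x)$ the first row of $T_z(x,y)$. For $z$ in a bounded set,
\begin{equation}\label{eq:flux}
\frac{d}{dx}Q(Y)=-\Im z\;\rho_y|u|^2,\qquad \int_x^{x+1}\rho_y|u|^2\asymp|Y(x)|^2 ,
\end{equation}
the second relation following from compactness. Since $T_z(x,y+x'\theta)=T_z(x+x',y)T_z(x',y)^{-1}$ and the orbits are dense, (iv) is equivalent to $\sup_{x,y}\|T_E(x,y)\|<\infty$.

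For $z\in\C_+$, let $Y_\pm=(u_\pm,\mu_yu_\pm')^\top$ be the solution which is square integrable at $\pm\infty$, normalized by $Y_\pm(0)=(1,\pm m_\pm(y,z))^\top$. The Weyl functions $m_\pm$ are, up to sign, the Dirichlet-to-Neumann coefficients. They take values in $\C_+$, are continuous in $(y,z)$ and are holomorphic in $z$. Put $\mathcal W=\det(Y_+,Y_-)=-m_+-m_-$. Green's function is $G(x,x')=u_-(x)u_+(x')/\mathcal W$ for $x\le x'$, and the Weyl matrix is
\[
M(y,z)=\frac{(Y_+Y_-^\top+Y_-Y_+^\top)(0)}{2\mathcal W}.
\]
For $v\in\R^2\setminus\{0\}$, $v^\top Mv$ maps $\C_+$ into $\C_+$, and the measure representing $\tr M$ is the spectral measure. Direct computation gives
\begin{gather}
\det M=-\tfrac14,\qquad m_\pm=\frac{-1\pm2M_{12}}{2M_{11}},\qquad M(y+x\theta,z)=T_z(x,y)M(y,z)T_z(x,y)^\top,\label{eq:M}\\
1\le |Y_+(x)|\,|Y_-(x)|/|\mathcal W|\le\|M(y+x\theta,z)\|+\tfrac12.\label{eq:angle}
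\end{gather}
For $m\in\C_+$ and $V=(1,m)^\top$, set $P(m)=\Re(VV^*)/Q(V)$. This is a bijection from $\C_+$ onto the real positive definite matrices of determinant $1$. If $m_+\to m$ and $m_-\to-\overline m$, then $M\to\frac i2P(m)$.

\begin{prop}\label{prop:weyl}
Fix a phase, let $z=E+i\eps$ and let $\eps\to0$.
\begin{enumerate}
\item[(a)] If $m_+$ and $m_-$ converge to points of $\C_+$, then $u_\eps$ converges in $H^1_{\rm loc}$ for every local perturbation and every $f$. The limit is the only solution proportional to $\lim u_\pm$ near $\pm\infty$.
\item[(b)] If, for the unperturbed medium and every $f$, $u_\eps$ is bounded (resp.\ convergent) in $L^2_{\rm loc}$, then $M$ is bounded (resp.\ convergent).
\end{enumerate}
\end{prop}

\begin{proof}
(a) The solutions of the perturbed equation which equal $Y_\pm$ near $\pm\infty$ converge locally uniformly. Their limits have constant fluxes of opposite signs, so they are independent. This gives both the convergence of Green's formula and uniqueness.

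(b) If $f$ is supported in $(-1,0)$, the Cauchy data of $u_\eps$ at $0$ are $\mathcal W^{-1}Y_+(0)Y_-(0)^\top\int\uu_z^\top f$. By \eqref{eq:flux} they are bounded (resp.\ convergent). It suffices to use two sources for which the vectors $\int\uu_E^\top f$ form a basis.
\end{proof}

\subsection{The Lyapunov exponent}\label{sec:lyap}
The Lyapunov exponent is the subharmonic function
\[
\gamma(z)=\lim_{L\to\infty}\frac1L\int_{\T^2}\log\|T_z(L,y)\|\,dy=\inf_{L>0}\frac1L\int_{\T^2}\log\|T_z(L,y)\|\,dy .
\]
The next identities go back to Johnson and Moser \cite{JM} and Kotani \cite{Ko}.

\begin{lem}\label{lem:kotani}
For $z=t+i\eps\in\C_+$,
\begin{equation}\label{eq:kotani}
2\gamma(z)=\eps\int_{\T^2}\frac{\rho_p}{\Im m_+},\qquad \partial_\eps\gamma(z)=\int_{\T^2}\rho_p\Im M_{11}.
\end{equation}
Moreover $\gamma(t+i\eps)\to\gamma(t)$ for every $t$, and $\gamma(t+i\eps)=O(\eps)$ for almost every $t\in\ZZ$.
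\end{lem}

\begin{proof}
For fixed $z$, the directions of $Y_\pm$ form a continuous invariant splitting, and $Q(Y_+)\asymp|Y_+|^2\asymp|u_+|^2$ decays at the rate $2\gamma$. The logarithmic derivative of $Q(Y_+)$ is $-\eps\rho_p/\Im m_+$, whence the first identity. That of $u_+$ gives $\gamma=-\Re\int m_+/\mu_p$. From $D(\pm m_\pm)=-z\rho_p-m_\pm^2/\mu_p$ we get
\[
D\Big(\frac{\partial_zm_+}{m_++m_-}\Big)=\rho_pM_{11}-\frac{\partial_zm_+}{\mu_p},
\]
and integration yields the second identity. So $\gamma(t+i\eps)$ is monotone in $\eps$. Its limit is $\gamma(t)$, because a segment is not thin at its endpoints \cite[Section 3.8]{Ra}. Finally, the Herglotz function $\int\rho_pM_{11}$ has a finite boundary value almost everywhere.
\end{proof}

We also use an idea of Jitomirskaya and Mavi \cite{JMa}.

\begin{lem}\label{lem:barrier}
Suppose that $\mu_p,\rho_p$ are Lipschitz and that $\gamma(E)>0$. If $q$ is a large denominator and $|z-E|\le1/q$, then for every phase, every interval of length $2q$ contains points $x_1<x_2$ with $\|T_z(x_2-x_1,y+x_1\theta)\|\ge q^9$.
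\end{lem}

\begin{proof}
Let $\gamma=\gamma(E)$ and $L=10\gamma^{-1}\log q$. There is $y_*$ with $\|T_E(L,y_*)\|\ge q^{10}$. By unique ergodicity, $\|T_E(x,y)\|\le Ce^{1.05\gamma x}$ for all $x\ge0$ and all $y$ \cite{Fu}. If $|y'-y_*|\le2/q$, Duhamel's formula and Gronwall's lemma give
\[
\|T_z(L,y')-T_E(L,y_*)\|\le CLq^{-1}e^{1.05\gamma L}=o(q^{10}).
\]
Every orbit segment of length $q+1$ contains such a point $y'$.
\end{proof}

\section{Towards limiting absorption: results for every irrational direction}\label{sec:soft}

\subsection{Two sufficient conditions}
The first lemma is a case of Kasahara's rescaling principle for canonical systems; see \cite{EKT,ELS}.

\begin{lem}\label{lem:average}
Fix a phase and a sequence $\eps_n\to0$. Suppose that
\[
H_n(t):=\eps_n\int_0^{t/\eps_n}\rho_y\,\uu_E^\top\uu_E\,dx\longrightarrow tH\quad\text{for all }t\in\R,
\]
with $H$ positive definite. Let $m$ be the root in $\C_+$ of $H_{11}+2H_{12}m+H_{22}m^2=0$. Then $m_+(y,E+i\eps_n)\to m$ and $m_-(y,E+i\eps_n)\to-\overline m$.
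\end{lem}

\begin{proof}
Write $Y_+(x)/|Y_+(0)|=T_E(x,y)c_n(\eps_nx)$. Then $c_n'=-i\Omega H_n'c_n$, where $\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The $H_n$ are nondecreasing, so they converge locally uniformly. By Gronwall's lemma and Ascoli's theorem, the $c_n$ are relatively compact, and every limit solves $c'=-i\Omega Hc$ with $|c(0)|=1$ and $Q(c)\ge0$.

The matrix $-i\Omega H$ has eigenvalues $\pm\sqrt{\det H}$, and its eigenvectors are $(1,m)^\top$ and $(1,\overline m)^\top$. Since $Q(c)'=-c^*Hc<0$ for every nonzero solution, the growing eigenvector is the one with negative flux. It cannot occur in $c$, so $c(0)$ is proportional to $(1,m)^\top$. The argument for $Y_-$ is symmetric.
\end{proof}

We combine it with the ergodic theorem, as is done at almost every energy in \cite{ALS}.

\begin{prop}\label{prop:ae}
If $\gamma(E+i\eps)=O(\eps)$, then for almost every $y$ there is $m(y)\in\C_+$ such that $m_+(y,E+i\eps)\to m(y)$ and $m_-(y,E+i\eps)\to-\overline{m(y)}$.
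\end{prop}

\begin{proof}
Let $\eps_n=8^{-n}$ and $P_n(y)=P(m_+(y,E+i\eps_n))$. As $Q(Y_+)$ decreases, \eqref{eq:flux} gives
\[
\tr P_n(y)=\frac{|Y_+(0)|^2}{Q(Y_+(0))}\le C\int_0^1\frac{dx}{\Im m_+(y+x\theta,E+i\eps_n)} .
\]
By \eqref{eq:kotani}, $(P_n)$ is bounded in $L^1$. Hence, for almost every $y$, $\tr P_n(y)\le2^n$ for large $n$. For such $y$ and fixed $x$, we have $T_{E+i\eps_n}=T_E+O(\eps_n)$ and $Q(Y_+(x))/Q(Y_+(0))=1+O(2^n\eps_n)$. Therefore
\[
P_n(y+x\theta)=T_E(x,y)P_n(y)T_E(x,y)^\top+O(4^n\eps_n).
\]
By Koml\'os's theorem \cite{Kom}, a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge almost everywhere. The limit $P\in L^1$ satisfies $P(y+x\theta)=T_EP(y)T_E^\top$, and $\det P\ge1$ by concavity of $\sqrt{\det}$.

The flow $(y,Y)\mapsto(y+x\theta,T_E(x,y)Y)$ thus preserves the bundle of ellipses $Y^\top P(y)^{-1}Y=1$. It also preserves the measure given by $dy$ and the image under $P(y)^{1/2}$ of the arc length on the unit circle. The function $\rho_pY_1^2$ is integrable for this measure. By Birkhoff's theorem, for almost every $y$, $L^{-1}\int_0^L\rho_y\uu_E^\top\uu_E$ has the same limit $H(y)$ as $L\to\pm\infty$.

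If $H(y)$ were singular, some solution $Y\ne0$ would have mean square zero, by \eqref{eq:flux}. This is impossible, since $|Y||\widetilde Y|\ge1$ for a second solution $\widetilde Y$, whose mean square is finite. Lemma \ref{lem:average} concludes.
\end{proof}

The next proof uses the exponential representation of Green's function, a standard tool for reflectionless operators \cite{Cr,GY}.

\begin{prop}\label{prop:dini}
If (vi) holds, then $M(y,E+i\eps)$ converges, uniformly in $y$, to $i$ times a real positive definite matrix. In particular, $m_\pm$ converge to points of $\C_+$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:kotani}, Proposition \ref{prop:ae} and Fubini's theorem, there is a dense set of phases for which $-iM(y,t+i0)$ is positive definite at almost every $t\in\ZZ$. Take such a phase and $v\in\R^2\setminus\{0\}$, and put $F(z)=-i\,v^\top M(y,z)v$. The argument of $F$ is bounded by $\pi/2$, and its boundary value vanishes almost everywhere on $\ZZ$. Hence
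\[
\log F(z)=\log|F(i)|+\frac1\pi\int_{\R\setminus\ZZ}\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\arg F(t+i0)\,dt .
\]
By (vi) and dominated convergence, for $z=E+i\eps$ the kernel converges in $L^1(\R\setminus\ZZ)$ to a real function. So $\log F(E+i\eps)$ is uniformly Cauchy, and its imaginary part tends uniformly to $0$, on a dense set of phases. By continuity this holds on $\T^2$. We conclude by polarization and \eqref{eq:M}.
\end{proof}

Theorem \ref{thm:soft} follows from Propositions \ref{prop:ae}, \ref{prop:dini} and \ref{prop:weyl}(a).

\subsection{A necessary condition}

\begin{prop}\label{prop:necessary}
If $\mu_p,\rho_p$ are Lipschitz and $E\in\Sigma$, then (ii) implies (iv).
\end{prop}

\begin{proof}
The sets $\{y:\ \sup_{0<\eps\le1}\|M(y,E+i\eps)\|\le n\}$ are closed. Their union is non-meagre by Proposition \ref{prop:weyl}(b), so one of them has an interior point. Every orbit enters its interior within a bounded time. By \eqref{eq:M},
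\begin{equation}\label{eq:Mbound}
\sup_{y\in\T^2}\ \sup_{0<\eps\le1}\|M(y,E+i\eps)\|<\infty .
\end{equation}

\textbf{Step 1: $\gamma(E)=0$.} Suppose not. Take a large denominator $q$, $\eps=q^{-3}$, $z=E+i\eps$, and put $n(x)=|Y_+(x)|$. For $x'\ge x$, \eqref{eq:flux} gives $c\,\eps\,n(x')^2\le Q(Y_+(x))\le n(x)^2$, that is,
\begin{equation}\label{eq:n}
n(x')\le Cq^{3/2}n(x).
\end{equation}
By \eqref{eq:angle} and \eqref{eq:Mbound}, the angle between $Y_+$ and $Y_-$ is bounded below and $|Y_-|\asymp|\mathcal W|/n$. So the transfer matrix from $x_1$ to $x_2$ has norm at most $C\max\{n(x_2)/n(x_1),\,n(x_1)/n(x_2)\}$. For the points of Lemma \ref{lem:barrier}, this and \eqref{eq:n} force $n(x_2)\le Cq^{-9}n(x_1)$. Using \eqref{eq:n} twice more, we find $n(x+2q)\le n(x)/2$ for all $x$. Thus, for $x\le x'$,
\[
|G(x,x')|\le C\,n(x')/n(x)\le Cq^{3/2}\,2^{-|x-x'|/(2q)} .
\]
Schur's test gives $\|(\mathcal A_y-z)^{-1}\|\le Cq^{5/2}$. But this norm equals $q^3$, since $E\in\Sigma$. This is a contradiction.

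\textbf{Step 2.} By Step 1, Lemma \ref{lem:kotani} and \eqref{eq:Mbound}, $\gamma(E+i\eps)=O(\eps)$. By Proposition \ref{prop:ae}, $M\to\frac i2P(m(y))$ for almost every $y$. For such a phase, \eqref{eq:M} and \eqref{eq:Mbound} show that $T_E(x,y)P(m(y))T_E(x,y)^\top$ is bounded in $x$. Hence so is $T_E(x,y)$.
\end{proof}

\section{Analysis of bounded solutions: construction of a Floquet mode}\label{sec:floquet}
In this section, Assumption \ref{ass} and condition (iv) are in force.

\subsection{Norms, frames and sections}
Let $\mathscr C^r$ be the space of continuous functions on $\T^2$ which are $C^r$ in $y_1$, uniformly in $y_2$. For $N\ge1$ we use the norms
\[
\|F\|_N=\sum_{0\le j<r}N^{-j}\|\partial_1^jF\|_\infty+N^{-r}\big[\partial_1^{\lfloor r\rfloor}F\big]_{r-\lfloor r\rfloor},
\]
where the bracket is the H\"older seminorm in $y_1$. We define $\|F\|_N'$ likewise with $r-1$ in place of $r$, so that $\|F\|_N=\|F\|_\infty+N^{-1}\|\partial_1F\|_N'$. These norms decrease with $N$. By scaling, the usual estimates for products and compositions hold with constants independent of $N$.

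Fix an even smooth function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $S_N$ be the Fourier multiplier $\chi(k_1/N)$. For $N'\ge N$, the classical approximation estimates read
\begin{equation}\label{eq:jackson}
\|(1-S_{N'})F\|_{N'}\le C(N/N')^r\|F\|_N,\qquad \|(1-S_N)F\|_\infty\le CN^{-1}\|\partial_1F\|_\infty .
\end{equation}

Let $\mathbb B$ be the real algebra of the matrices $\left(\begin{smallmatrix}a&\overline b\\b&\overline a\end{smallmatrix}\right)$. Its elements of determinant $1$ form $SU(1,1)$. Put
\[
J=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad \Gamma(g)=\begin{pmatrix}0&\overline g\\g&0\end{pmatrix},\qquad Z_w=\frac{I+\Gamma(w)}{\sqrt{1-|w|^2}}\quad(|w|<1).
\]
A change of unknown by a matrix function $Z$ turns the matrix $X$ of a system into $X^Z=Z^{-1}(XZ-DZ)$. We use the following terms.
\begin{itemize}
\item A \emph{generator} is a function $X=\phi J+\Gamma(g)\in\mathscr C^r$ with $\phi$ real.
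\item A \emph{gauge} is a map $Z:\T^2\to SU(1,1)$ with $Z,DZ\in\mathscr C^r$. For real $\psi$, the gauge $e^{\psi J}$ changes $(\phi,g)$ into $(\phi-D\psi,e^{2i\psi}g)$.
\item A \emph{frame} is a matrix function $B=(\Psi,\overline\Psi)$ with $Q(\Psi)=1$ and $B,DB\in\mathscr C^r$. Then $A_t^B$ is a generator for real $t$, and $BZ$ is a frame for every gauge $Z$.
\item A \emph{section} of $X$ is a continuous function $w$ with $|w|<1$ such that the field of lines $\C(1,w)^\top$ is invariant, that is,
\begin{equation}\label{eq:riccati}
Dw=g-2i\phi\,w-\overline g\,w^2 .
\end{equation}
Its \emph{size} is $\Delta=\max_{\T^2}\artanh|w|$, the largest hyperbolic distance from $w$ to $0$. A gauge $Z$ carries $w$, by hyperbolic isometries, to a section of $X^Z$, whose size we call $\Delta'$.
\end{itemize}

A bounded linear cocycle over a minimal system preserves a continuous field of positive definite quadratic forms (Yoccoz \cite[Proposition 1]{Yo}; see also \cite[Theorem A]{CNP}). So (iv) provides a continuous $m:\T^2\to\C_+$ such that $\C(1,m)^\top$ is invariant under $T_E$. We fix it. In each frame $B$ it defines a section of $A_E^B$, of size $\Delta(B)$. Frames with $\Delta(B)\le1$ exist, as one sees by smoothing $m$, and they take values in a fixed compact set.

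\subsection{One reduction step}
Given $\xi\in\R$ and $\eta>0$, let $\mathcal LF=DF-\xi[J,F]$. The group
\[
e^{x\mathcal L}F=e^{-x\xi J}F(\cdot+x\theta)\,e^{x\xi J}
\]
is isometric for all our norms. Let $h_0$ be the real Schwartz function with $\int h_0(x)e^{2ixd}dx=\chi(d)$, and let $h_1(x)=\int_{-\infty}^xh_0-\mathbf 1_{x>0}$. Define
\[
\Pi=\int_\R\eta\,h_0(\eta x)\,e^{x\mathcal L}\,dx,\qquad \mathcal K=\int_\R h_1(\eta x)\,e^{x\mathcal L}\,dx .
\]
These operators preserve $\mathbb B$-valued functions, commute with $\partial_1$, and satisfy
\begin{equation}\label{eq:K}
\mathcal L\mathcal K=1-\Pi,\qquad \|\Pi\|\le C,\qquad \|\mathcal K\|\le C/\eta .
\end{equation}
We also apply them to scalar functions, with $\mathcal L=D$. The operator $\Pi$ multiplies $\widehat F_{11}(k)$ by $\chi(\pi k\cdot\theta/\eta)$ and $\widehat F_{21}(k)$ by $\chi((\xi+\pi k\cdot\theta)/\eta)$.

The next lemma is a H\"older version of the elimination of non-resonant terms of Hou and You \cite{HY}. Its constants, and those of Lemma \ref{lem:step}, depend only on $r$ and $\chi$.

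\begin{lem}\label{lem:nf}
There is $c_0>0$ with the following property. Let $F$ be a traceless complex matrix function with $\|F\|_N\le\alpha\le c_0\eta$. Then there are $Z$ with $\det Z=1$ and a traceless $\widetilde F$ such that
\[
(\xi J+F)^Z=\xi J+\Pi\widetilde F,\qquad \|Z-I\|_N\le C\alpha/\eta,\qquad \|\widetilde F-F\|_N\le C\alpha^2/\eta .
\]
If $F$ is a generator, then so is $\widetilde F$, and $Z$ is a gauge.
\end{lem}

\begin{proof}
By \eqref{eq:K}, the map $H\mapsto F+F\,\mathcal KH-(\mathcal KH)(\Pi H)$ is a contraction of the ball $\|H\|_N\le2\alpha$. For its fixed point, the identity $\mathcal L\mathcal KH=H-\Pi H$ means that $(\xi J+F)^{I+\mathcal KH}=\xi J+\Pi H$. Dividing $I+\mathcal KH$ by the square root of its determinant replaces $H$ by its traceless part $\widetilde F$. All these operations preserve $\mathbb B$.
\end{proof}

Let $N'\ge N$, and suppose that
\begin{equation}\label{eq:sep}
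|k\cdot\theta|>\eta\quad\text{whenever }k\ne0,\ |k_1|\le2N'.
\end{equation}
We call $k$ \emph{resonant} if $|k_1|\le N'$ and $|\xi+\pi k\cdot\theta|\le\eta$. There is at most one resonant $k$, and every generator $F$ satisfies
\begin{equation}\label{eq:onemode}
S_{N'}\Pi F=aJ+\Gamma(ge_k),\qquad ia=\widehat F_{11}(0),\quad |g|\le|\widehat F_{21}(k)|,
\end{equation}
with constants $a,g$. Here $g=0$ if there is no resonant vector.

A single mode can be removed explicitly. Let $d=\xi+\pi k\cdot\theta$ and $0<|g|\le|d|/2$. Put $d'=d\sqrt{1-|g|^2/d^2}$ and $b=-ig/(d+d')$. Then $2idb=g-\overline gb^2$, which gives
\begin{equation}\label{eq:diag}
\big(\xi J+\Gamma(ge_k)\big)^{Z_{be_k}}=(\xi+d'-d)J,\qquad |d'-d|\le|g|,\qquad \frac{|g|}{2|d|}\le|b|\le\frac12 .
\end{equation}

The key point is inequality \eqref{eq:descent} below: removing a resonance lowers the size of the section in proportion to the change of frame. It plays the role of Sidon's theorem, by which a bounded lacunary Fourier series converges absolutely.

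\begin{lem}\label{lem:step}
Let $X=\xi J+F$ be a generator with $\|F\|_N\le\alpha\le c_0\eta$, where $c_0$ is small enough, and let \eqref{eq:sep} hold. Suppose that either (a) there is no resonant vector, or (b) $X$ has a section of size $\Delta\le1/20$. Then there are $\beta\in[0,1/2]$ and a gauge $Z$, homotopic to $I$, such that $X^Z=\xi'J+F'$ with
\[
|\xi'-\xi|\le C\alpha,\qquad \|F'\|_{N'}\le C_0\,\alpha\,(N/N')^r,\qquad \|Z-I\|_{N'}\le C(\alpha/\eta+\beta).
\]
In case (a), $\beta=0$. In case (b),
\begin{equation}\label{eq:descent}
\Delta'\le\Delta+C\alpha/\eta-\beta/2 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:nf}, \eqref{eq:onemode} and \eqref{eq:jackson}, a first gauge brings $X$ to the form
\[
(\xi+a)J+\Gamma(ge_k)+R,\qquad |a|+|g|\le C\alpha,\quad \|R\|_{N'}\le C\alpha(N/N')^r .
\]
In case (b), the section $w$ of this generator has size $\Delta_1\le\Delta+C\alpha/\eta\le1/10$. Let $K$ be a large absolute constant. If $|g|\le K\|R\|_\infty$, which includes case (a), we take $F'=\Gamma(ge_k)+R$ and $\beta=0$.

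Suppose that $|g|>K\|R\|_\infty$, and let $d=\xi+a+\pi k\cdot\theta$. The $k$-th Fourier coefficient of \eqref{eq:riccati} gives
\[
|2id\,\widehat w(k)-g|\le|g|/100+2\|R\|_\infty .
\]
As $|\widehat w(k)|\le1/10$, it follows that $|g|\le|d|/2$. We apply \eqref{eq:diag}, with $\xi+a$ in place of $\xi$, and set $\beta=|b|$ and $F'=Z_{be_k}^{-1}RZ_{be_k}$. Only \eqref{eq:descent} remains to be proved.

Write the new section as $ve_k$. Then $|v|\le3/5$, and
\[
w=e_k\,\frac{v+b}{1+\overline bv},\qquad Dv=-2id'v+O(\|R\|_\infty).
\]
Start from a point where $|v|$ is maximal and follow the flow. In a time $\pi/|d'|$, $v$ makes a full turn, up to an error $C\|R\|_\infty/|d|\le C\beta/K$. So at some point $v$ is within $C\beta/K$ of $v_0=\|v\|_\infty\,b/|b|$. Since $v_0$ and $b$ have the same argument,
\[
\artanh\Big|\frac{v_0+b}{1+\overline bv_0}\Big|=\Delta'+\artanh\beta .
\]
Hence $\Delta_1\ge\Delta'+\beta-C\beta/K\ge\Delta'+\beta/2$.
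\end{proof}

\subsection{Reaching the perturbative regime}
We have made no smallness assumption, so we must first find a frame from which Lemma \ref{lem:step} can be iterated. In \cite{Kr,AK,FK}, this kind of reduction relies on renormalization. We mollify the section instead, and use a commutator estimate of Friedrichs type. Let $\osc_{1/N}w$ be the supremum of $|w(y_1+t,y_2)-w(y)|$ over $y$ and $|t|\le1/N$.

\begin{lem}\label{lem:smooth}
Let $X$ be a generator with a section $w$ of size at most $1$. For every $N\ge1$ there is a gauge $Z$ with $\|Z\|_N\le C$ such that $X^Z=\phi J+\Gamma(g)$ satisfies
\[
N\|g\|_N+\|\partial_1\phi\|_N'\le C\|\partial_1X\|_N',\qquad \Delta'\le C\osc_{1/N}w ,
\]
where $C$ does not depend on $X,w,N$. Moreover, as $N\to\infty$, $N\|g\|_\infty+\|\partial_1g\|_\infty\to0$ and $\partial_1\phi$ converges uniformly.
\end{lem}

\begin{proof}
Put $\lambda=\|\partial_1X\|_N'$.

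\textbf{Step 1: The off-diagonal part.} The matrix $U=Z_wJZ_w^{-1}=Z_w^2J$ has constant eigenvalues and invariant eigenlines, so $DU=[X,U]$. Let $U_N=\kappa_N*U$, where the convolution is in $y_1$ and $\kappa_N=N\kappa(N\cdot)$ for a smooth even probability density $\kappa$ supported in $[-1,1]$. The set $\{aZ_h^2:\ a\ge1,\ |h|\le\|w\|_\infty\}$ is convex. Hence $U_N=aZ_hJZ_h^{-1}$, where $a\ge1$ and $h$ are smooth functions of $U_N$. In particular $|h-w|\le C\osc_{1/N}w$, and the $j$-th derivatives of $a$ and $h$ in $y_1$ are $O(N^j)$ for every $j$.

Consider $\mathcal E=DU_N-[X,U_N]$. For any $y^0$, with $\widetilde X=X-X(y^0)$,
\begin{equation}\label{eq:comm}
\mathcal E=\kappa_N*[\widetilde X,U]-[\widetilde X,U_N].
\end{equation}
In the variable $t$ defined by $y=y^0+(t/N,0)$, $|t|\le3$, the $C^r$ norm of $\widetilde X$ is at most $C\lambda/N$. Hence $\|\mathcal E\|_N\le C\lambda/N$.

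As $N\to\infty$, in the same variable, $N\widetilde X\to t\,\partial_1X(y^0)$ in $C^1$ and $U\to U(y^0)$ in $C^0$, uniformly in $y^0$. The right side of \eqref{eq:comm} vanishes for these limits, since $\kappa$ is even. So $N\|\mathcal E\|_\infty+\|\partial_1\mathcal E\|_\infty\to0$.

Write $X^{Z_h}=\phi_0J+\Gamma(g_0)$. Then $Z_h^{-1}\mathcal EZ_h=(Da)J-a[X^{Z_h},J]$, whose lower left entry is $-2iag_0$. So $g_0$ satisfies the same estimates as $\mathcal E$.

\textbf{Step 2: The diagonal part.} Let $V=Z_h^{-1}\partial_1Z_h$. Then $V_{11}=iv$ with $v$ real, and $\|V\|_N'\le CN$. Differentiation gives
\[
\partial_1(X^{Z_h})=Z_h^{-1}(\partial_1X)Z_h+[X^{Z_h},V]-DV .
\]
The upper left entry reads $\partial_1\phi_0=p-Dv$, with
\[
ip=\big(Z_h^{-1}(\partial_1X)Z_h\big)_{11}+\overline{g_0}\,V_{21}-g_0V_{12}.
\]
By Step 1, $\|p\|_N'\le C\lambda$, and $p$ converges uniformly as $N\to\infty$.

Let $\langle\cdot\rangle$ denote the mean in $y_1$. Then $\langle p\rangle=D\langle v\rangle$. Define $\psi$ by $\partial_1\psi=\langle v\rangle-v$ and $\langle\psi\rangle=0$, and take $Z=Z_he^{\psi J}$. We have $\|e^{i\psi}\|_N\le C$, $g=e^{2i\psi}g_0$ and $\partial_1\phi=p-\langle p\rangle$, which proves all the claims.
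\end{proof}

\begin{prop}\label{prop:almost}
For some arbitrarily large $N$, there is a frame $B$ such that $\Delta(B)\le1/40$ and $A_E^B=\xi J+F$, with $\xi\in\R$ and $\|F\|_N\le N^{-s}$.
\end{prop}

\begin{proof}
For a denominator $q$, say that a frame has property $\mathcal H(q,\lambda)$ if
\[
\Delta(B)\le1,\qquad \|\partial_1B\|_\infty\le C_1q,\qquad \|\partial_1A_E^B\|_q'\le\lambda .
\]
The constant $C_1\ge1$ is fixed in Step 2.

\textbf{Step 1: Initialization.} Let $\lambda>0$. Take a frame with $\Delta\le1$ and apply Lemma \ref{lem:smooth} with $N\to\infty$. The limit of $\partial_1\phi$ is continuous and has zero mean in $y_1$. As $\delta$ is irrational, it is within $\lambda/2$ of $\partial_1D\psi$ for some real trigonometric polynomial $\psi$. Apply the further gauge $e^{\psi J}$, which does not depend on $N$. For $N$ large we obtain a frame with $\Delta(B)\le1$ and $\|\partial_1A_E^B\|_\infty<\lambda$. It has property $\mathcal H(q,\lambda)$ for all large $q$.

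\textbf{Step 2: Passing to a larger denominator.} Fix $s_1\in(s,r)$. We choose a large $K$, then a large $\Lambda\ge4KC_1$. Suppose that $B$ satisfies $\mathcal H(q,\lambda)$, with $q$ large and $\lambda\le1/\Lambda$. Let $q_+$ be the first denominator with $q_+\ge\Lambda q$, and set
\[
N=K\max(C_1q,\lambda q_+),\qquad N'=q_+/4\ge N,\qquad \eta=1/(2q_+).
\]
Condition \eqref{eq:sep} holds by \eqref{eq:cf}. We apply three gauges.

The first is that of Lemma \ref{lem:smooth} at scale $N$. It yields $\phi J+\Gamma(g)$ with $N\|g\|_N+\|\partial_1\phi\|_N'\le C\lambda$. The section is a smooth function of $(B,m)$, so the new size is at most $C(1/K+\osc_{1/N}m)\le1/80$.

The second is $e^{\psi J}$ with $\psi=\mathcal K\phi$. Since $\|\partial_1\psi\|_N'\le C\lambda q_+\le CN$, we have $\|e^{i\psi}\|_N\le C$. This gauge keeps the size and replaces $\phi$ by $\Pi\phi=\xi+\phi_1$, where $\xi=\widehat\phi(0)$. By \eqref{eq:cf}, $S_{q_+}\phi_1=0$, so $\|\phi_1\|_\infty\le C\lambda/q_+$ by \eqref{eq:jackson}. The generator is now $\xi J+F$ with
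\[
\|F\|_N\le\alpha:=C\lambda/N\le C\eta/K .
\]

The third is that of Lemma \ref{lem:step}(b). For $K$ large we obtain a frame $B_+$ with $\Delta(B_+)\le1/40$ and $A_E^{B_+}=\xi_+J+F_+$, where
\begin{equation}\label{eq:rec}
q_+\|F_+\|_{q_+}\le C\lambda\,(N/q_+)^{r-1}\le\lambda_+:=\lambda\,\max(q/q_+,\lambda)^{s_1-1}.
\end{equation}
The last inequality holds for $\Lambda$ large, because the maximum is at most $1/\Lambda$ and $s_1<r$.

The three gauges are bounded in $\|\cdot\|_{N'}$ independently of $C_1$, $K$ and $\Lambda$. So $\|\partial_1B_+\|_\infty\le C_2(C_1q+q_+)\le2C_2q_+$, with $C_2\ge1$ independent of these constants. We fix $C_1=2C_2$. Then $B_+$ satisfies $\mathcal H(q_+,\lambda_+)$.

\textbf{Step 3: Iteration.} We repeat Step 2 indefinitely. Put $a=\log(1/\lambda)$, $b=\log q$ and $t=b_+/b-1$. Since $\tau>\mm(\delta)-1$, we have $q_+\le q^\tau$ for large $q$, so $t\le\tau-1<s-1$. Suppose that $a\le(s-1)b$ from some stage on. Then \eqref{eq:rec} gives
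\[
\frac{a_+}{a}=1+(s_1-1)\min\Big(\frac{tb}{a},1\Big)\ge1+\frac{s_1-1}{s-1}\,t .
\]
So $a/b$ is multiplied at each stage by at least $1+ct$, with $c>0$ fixed. The sum of the successive values of $t$ diverges, because $b\to\infty$. Hence $a/b\to\infty$, a contradiction. Therefore $\lambda\le q^{1-s}$ infinitely often, and \eqref{eq:rec} concludes the proof.
\end{proof}

\subsection{Convergence of the frames}
From now on, $\Lambda\ge2$ is a constant with $C_0\Lambda^{-r}\le\Lambda^{-s}$. To a triple $(N_0,\alpha_0,\eta_0)$ we associate the sequences
\begin{equation}\label{eq:schedule}
N_j=\Lambda^jN_0,\qquad \alpha_j=\Lambda^{-sj}\alpha_0,\qquad \eta_j=\Lambda^{-\nu j}\eta_0 .
\end{equation}
Suppose that $\alpha_0/\eta_0$ and $\eta_0N_0^\tau$ are small. Then $(N,N',\alpha,\eta)=(N_j,N_{j+1},\alpha_j,\eta_j)$ satisfies $\alpha\le c_0\eta$ and, by \eqref{eq:dioph}, condition \eqref{eq:sep}. With these parameters, Lemma \ref{lem:step} returns $\|F'\|_{N_{j+1}}\le\alpha_{j+1}$. Note also that $\sum\alpha_j/\eta_j\le C\alpha_0/\eta_0$.

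\begin{prop}\label{prop:floquet}
There are $\xi\in\R$ and frames $B_j$ such that, with $N_j=\Lambda^jN_0$,
\begin{equation}\label{eq:frames}
\|B_j\|_{N_j}\le C,\qquad \sum_j\|B_{j+1}-B_j\|_\infty<\infty,\qquad \|A_E^{B_j}-\xi J\|_{N_j}\le CN_j^{-s}.
\end{equation}
If $(\Psi,\overline\Psi)$ is their limit, then $(\xi,\Psi)$ is a Floquet mode. One can arrange that
\begin{equation}\label{eq:outgoing}
\int_{\T^2}\rho_p\,\Psi_1^2\,\overline{e_k}=0\quad\text{if }\ \xi+\pi k\cdot\theta=0 .
\end{equation}
\end{prop}

\begin{proof}
Take $B_0$ and a large $N_0$ from Proposition \ref{prop:almost}, and let $\alpha_0=N_0^{-s}$ and $\eta_0=N_0^{-\nu}$. We iterate Lemma \ref{lem:step}(b), obtaining frames $B_{j+1}=B_jZ^{(j)}$ and numbers $\xi_j,\beta_j$. Summing \eqref{eq:descent} gives
\[
\Delta(B_n)+\frac12\sum_{j<n}\beta_j\le\frac1{40}+C\,\frac{\alpha_0}{\eta_0}\le\frac1{20}.
\]
So the iteration never stops, and $\sum\|Z^{(j)}-I\|_{N_{j+1}}<\infty$. This gives the first two estimates. The third follows from $|\xi_{j+1}-\xi_j|\le C\alpha_j$. In the limit $DB=A_EB-\xi BJ$, so $(\xi,\Psi)$ is a Floquet mode.

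There is at most one $k$ with $\xi+\pi k\cdot\theta=0$. If it exists, the gauges $Z_{be_k}$ with constant $|b|<1$ leave $\xi J$ unchanged, so we may replace every $B_j$ by $B_jZ_{be_k}$. Put $a_0=\int\rho_p|\Psi_1|^2$ and $a_1=\int\rho_p\Psi_1^2\overline{e_k}$. The integral in \eqref{eq:outgoing} becomes a positive multiple of $a_1+2a_0b+\overline{a_1}b^2$, which has a root in the unit disc if $|a_1|<a_0$. If we had $|a_1|=a_0$, the square of the solution $e^{i\xi x}\Psi_1(x\theta)$ would have a constant argument. This is excluded, since its flux is $1$.
\end{proof}

\section{Limiting absorption principle}\label{sec:lap}
In the first three subsections, Assumption \ref{ass} and condition (iv) remain in force, and we use the objects of Proposition \ref{prop:floquet}.

\subsection{A normal form near the frequency}
Write $B_j=(\Psi^j,\overline{\Psi^j})$. Then $A_z^{B_j}=A_E^{B_j}+(z-E)W_j$, where
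\begin{equation}\label{eq:W}
W_j=\tfrac12\rho_p|\Psi^j_1|^2\,J+\Gamma(\sigma_j),\qquad \sigma_j=-\tfrac i2\rho_p(\Psi^j_1)^2,\qquad \|W_j\|_{N_j}\le C .
\end{equation}
The numbers $\ell_j=\frac12\int\rho_p|\Psi_1^j|^2$ converge to $\ell=\frac12\int\rho_p|\Psi_1|^2>0$.

Fix $\kappa>0$ with $1+\kappa\le s/\nu$ and $\tau(1/\nu+\kappa)<1-\kappa$. For small $\eps$, let $j=j(\eps)$ be the largest index with $N_j\le\eps^{-1/\nu}$, and put
\[
N'_\eps=\eps^{-1/\nu-\kappa},\qquad \eta=\eps^{1-\kappa}.
\]
Then $\eta(N_\eps')^\tau\to0$, so \eqref{eq:sep} holds. Let $k_\eps$ be the resonant vector, if there is one.

For complex $z$ with $|z-E|\le\eps$, we have $A_z^{B_j}=\xi J+(z-E)W_j+O(\eps^{1+\kappa})$ in $\|\cdot\|_{N_j}$. Lemma \ref{lem:nf}, \eqref{eq:onemode} and \eqref{eq:jackson} provide $Z$ with $\|Z-I\|_{N_j}\le C\eps^\kappa$ and
\begin{equation}\label{eq:normal}
A_z^{B_jZ}=\xi J+(z-E)\big(\ell_jJ+\Gamma(g_\eps e_{k_\eps})\big)+R,\qquad \|R\|_{N'_\eps}\le C\eps^{1+\kappa}.
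\end{equation}
Here $|g_\eps|\le|\widehat{\sigma_j}(k_\eps)|$, and $g_\eps=0$ if there is no resonance. For real $z$, $Z$ is a gauge. Moreover,
\begin{equation}\label{eq:gto0}
g_\eps\to0\quad\text{as }\eps\to0 .
\end{equation}
Indeed, $\sigma_j$ converges uniformly. If $\xi+\pi k\cdot\theta=0$ for some $k$, then $k_\eps=k$ for small $\eps$, and \eqref{eq:outgoing} applies. Otherwise $|k_\eps|\to\infty$, and the Riemann--Lebesgue lemma applies.

\subsection{Convergence of the fundamental eigenpair}

\begin{prop}\label{prop:regular}
For $z=E+i\eps$ with $\eps$ small, $Y_+(x)$ is proportional to $e^{i\xi_\eps x}\Psi_\eps(y+x\theta)$ for every phase, where $\Psi_\eps$ is continuous and
\[
\|\Psi_\eps-\Psi\|_\infty\to0,\qquad \xi_\eps=\xi+i\eps\ell+o(\eps).
\]
The same holds for $Y_-$, with $\overline\Psi$ and $-\xi-i\eps\ell$. In particular, $\omega$ is regular.
\end{prop}

\begin{proof}
By \eqref{eq:normal} and \eqref{eq:gto0}, $A_z^{B_jZ}=(\xi+i\eps\ell)J+R'$ with $\|R'\|_{N_\eps'}=o(\eps)$. The field of lines $\C(1,w)^\top$ is invariant if
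\[
(D+2i\xi-2\eps\ell)\,w=R'_{21}-2R'_{11}w-R'_{12}w^2 .
\]
The operator on the left has the inverse $F\mapsto-\int_0^\infty e^{(2i\xi-2\eps\ell)x}F(\cdot+x\theta)\,dx$, of norm at most $1/(2\eps\ell)$. The contraction principle gives a solution with $\|w\|_{N_\eps'}=o(1)$. Along these lines, the first component of a solution has the logarithmic derivative $i\xi-\eps\ell+p$, where $p=R'_{11}+R'_{12}w$ and $\|p\|_{N_\eps'}=o(\eps)$.

We now solve $D\psi=p-\widehat p(0)$. Write $p-\widehat p(0)=\sum_{n\ge0}p_n$, where $p_0=S_{N_\eps'}p-\widehat p(0)$ and $p_n=(S_{2^nN_\eps'}-S_{2^{n-1}N_\eps'})p$. By \eqref{eq:jackson}, $\|p_n\|_\infty\le C\eps2^{-nr}$. By \eqref{eq:dioph}, $\Pi p_n=0$ for the threshold $\eta=c(2^nN_\eps')^{-\tau}$. So \eqref{eq:K} yields a continuous solution with
\[
\|\psi\|_\infty\le C\eps\,(N_\eps')^\tau\sum_n2^{n(\tau-r)}\longrightarrow0 .
\]
Take $\Psi_\eps=e^\psi B_jZ(1,w)^\top$ and $\xi_\eps=\xi+i\eps\ell-i\widehat p(0)$. The corresponding solution decays at $+\infty$, so it is a multiple of $Y_+$. Exchanging the two coordinates gives $Y_-$.

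Regard $R_\pm$ as the linear forms $Y\mapsto\mp Y_2-i\zeta Y_1$, so that
\begin{equation}\label{eq:robin}
|R_+Y|^2-|R_-Y|^2=4\zeta\,Q(Y).
\end{equation}
The function $\varphi_\eps=R_+\Psi_\eps(\cdot,0)$ satisfies $\mathcal P_\eps\varphi_\eps=e^{i\xi_\eps}\varphi_\eps$ and $\mathcal S_\eps\varphi_\eps=e^{i\xi_\eps}R_-\Psi_\eps(\cdot,0)$. It converges uniformly to $R_+\Psi(\cdot,0)$, which does not vanish by \eqref{eq:robin}. Its winding number $n$ is therefore constant for small $\eps$, and the fundamental eigenfunction is $e^{-2\pi iny_1}\varphi_\eps(y_1)/\varphi_\eps(0)$. The required convergences follow, and $Q_0=4\zeta|R_+\Psi(0)|^{-2}>0$. The left half-line is identical.
\end{proof}

\subsection{Case of the neighbouring real frequencies}
Let $\mathcal R\subset\ZZ$ be the set of real $t$ for which $T_t$ is bounded.

\begin{prop}\label{prop:neighbours}
We have $\displaystyle\int_{(E-1,E+1)\setminus\mathcal R}\frac{dt}{|t-E|}<\infty$. In particular, (vi) holds.
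\end{prop}

\begin{proof}
Let $\eps$ run through the small powers of $1/2$, and let $I_\eps=\{t:\ \eps/2<|t-E|\le\eps\}$. We must show that $\sum\eps^{-1}|I_\eps\setminus\mathcal R|<\infty$.

\textbf{Step 1: The first resonance.} If $g_\eps\ne0$, let $d_\eps=\xi+\pi k_\eps\cdot\theta$, and discard the $t\in I_\eps$ such that
\[
|d_\eps+(t-E)\ell_j|<2\eps|g_\eps| .
\]
They form a set of measure at most $C\eps|g_\eps|$. By \eqref{eq:gto0}, this set is empty unless $\ell\eps/4\le|d_\eps|\le2\ell\eps$, in which case we call $\eps$ \emph{critical}. For the remaining $t$, we remove the mode in \eqref{eq:normal} by \eqref{eq:diag}. We obtain a frame in which $A_t$ becomes $\xi_0(t)J+F$, with $|\xi_0(t)-\xi|\le C\eps$ and $\|F\|_{N_\eps'}\le C\eps^{1+\kappa}$.

\textbf{Step 2: The later resonances.} Let $(\tilde N_i,\tilde\alpha_i,\tilde\eta_i)$ be the sequences \eqref{eq:schedule} starting from $(N_\eps',\,C\eps^{1+\kappa},\,\eps^{1+\kappa/2})$. We iterate Lemma \ref{lem:step}(a), and we discard $t$ at the first stage $i$ at which a resonant vector appears. Up to that stage, the frames are uniformly bounded and homotopic to $B_j$, and the generator is $\xi_i(t)J+O(\tilde\alpha_i)$ with $|\xi_i(t)-\xi|\le C\eps$. If $t$ is never discarded, the frames converge to a Floquet mode, so $t\in\mathcal R$.

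We claim that if $t<t'$ both reach stage $i$, then
\begin{equation}\label{eq:twist}
\xi_i(t')-\xi_i(t)\ge c\,(t'-t)-C\tilde\alpha_i .
\end{equation}
Let $Y=(u,\mu_yu')^\top$ be a nonzero real solution at the energy $t'$. Let $(a,\overline a)$ and $(b,\overline b)$ be its coordinates in the frames of $t$ and $t'$ respectively. Formula \eqref{eq:W}, which is valid in any frame, gives
\[
(\arg a)'=\xi_i(t)+(t'-t)\frac{\rho_yu^2}{4|a|^2}+O(\tilde\alpha_i),\qquad (\arg b)'=\xi_i(t')+O(\tilde\alpha_i).
\]
The difference $\arg a-\arg b$ is bounded on $\R$, because the two frames are homotopic. Also $|a|\asymp|Y|$, so by \eqref{eq:flux} the integral of $\rho_yu^2/|a|^2$ over any unit interval is bounded below. Averaging in $x$ proves \eqref{eq:twist}.

By \eqref{eq:twist}, the $t$ discarded at stage $i$ because of a given $k$ form a set of diameter at most $C\tilde\eta_i$. Such a $k$ satisfies $|k_1|\le\tilde N_{i+1}$ and $|\xi+\pi k\cdot\theta|\le C\eps$. By \eqref{eq:dioph}, there are at most $C(1+\eps\tilde N_i^\tau)$ of them. Since $\nu>\tau$ and $\eps\tilde N_0^\tau\le1$, the measure discarded in this step is at most
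\[
C\sum_i\tilde\eta_i\,(1+\eps\tilde N_i^\tau)\le C\eps^{1+\kappa/2}.
\]

\textbf{Step 3: Summation over the critical scales.} Let $\eps_1>\eps_2>\cdots$ be the critical values. It remains to prove that $\sum|g_{\eps_n}|<\infty$. Put $\eps=\eps_n$, $\eps'=\eps_{n+4}\le\eps/16$, $j=j(\eps)$ and $j'=j(\eps')$. Then $|d_{\eps'}|<|d_\eps|$. As $k_\eps$ is the only resonant vector at the scale $\eps$, the first component of $k_{\eps'}$ exceeds $N_\eps'$ in modulus. So $|\widehat{\sigma_j}(k_{\eps'})|\le C(N_j/N_\eps')^r\le C\eps^\kappa$, and
\[
|g_{\eps'}|\le|\widehat{\sigma_j}(k_{\eps'})|+\|\sigma_{j'}-\sigma_j\|_\infty\le C\eps^\kappa+C\sum_{j\le i<j'}\|B_{i+1}-B_i\|_\infty .
\]
When we sum over $n$, each index $i$ occurs at most four times. The series converges by \eqref{eq:frames}.
\end{proof}

\subsection{Characterization of the regular frequencies}

\begin{proof}[Proof of Theorem \ref{thm:main}]
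The implications (i)$\Rightarrow$(ii) and (v)$\Rightarrow$(iv) are immediate, and (ii)$\Rightarrow$(iv) is Proposition \ref{prop:necessary}. Condition (iv) implies (v), (iii) and (vi) by Propositions \ref{prop:floquet}, \ref{prop:regular} and \ref{prop:neighbours}. Theorem \ref{thm:soft} gives (vi)$\Rightarrow$(i).

It remains to see that (iii) implies (iv), which is implicit in \cite[Section 5]{AFJ}. Let $V_\eps(y_1)$ be the Cauchy data at $0$ of $\varphi_{0,\eps}(y_1)u_{y_1,\eps}$. Then
\[
T_{E+i\eps}(1,(y_1,0))V_\eps(y_1)=\lambda_{0,\eps}V_\eps(y_1+\delta),\quad R_+V_\eps=\varphi_{0,\eps},\quad \lambda_{0,\eps}R_-V_\eps=\mathcal S_\eps\varphi_{0,\eps}.
\]
The first relation keeps $\lambda_{0,\eps}$ away from $0$. So $V_\eps$ converges uniformly, along the given sequence, to some $V$, and $4\zeta Q(V)=Q_0\ne0$ by \eqref{eq:robin}. Conservation of the flux gives $|\lambda_0|=1$. The solution with data $V(0)$ is therefore bounded, and it is independent of its conjugate.

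The last assertion follows from Propositions \ref{prop:regular} and \ref{prop:weyl}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The density equals $\pi^{-1}\Im\tr M(y,t+i0)$ almost everywhere. We first check that almost every $t$ where it is positive lies in $\ZZ$, by the argument of Last and Simon \cite{LS}. At almost every such $t$, one of $m_\pm(t+i0)$ lies in $\C_+$. By symmetry we consider $m_+$.

The Dirichlet and Neumann spectral measures of the right half-line have absolutely continuous densities $\pi^{-1}\Im m_+$ and $\pi^{-1}\Im(-1/m_+)$. Let $n(t)$ be the smaller one. The two half-line Green's functions at $z=i$ are bounded on the diagonal, by coercivity. Their eigenfunction expansions give
\[
\sup_{x\ge0}\int_\R|\uu_t(x)|^2\,\frac{n(t)}{1+t^2}\,dt<\infty .
\]
By Fatou's lemma, for almost every $t$ with $n(t)>0$, $\int_0^{3q}|\uu_t|^2=O(q)$ along a sequence of denominators. By \eqref{eq:flux}, the transfer matrices between points of $[0,2q]$ are then $O(q)$. Lemma \ref{lem:barrier} shows that $\gamma(t)=0$.

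If the density is positive almost everywhere, (vi) thus holds on all of $I$. If it is continuous, let $U\subset I$ be the open set where it is positive. This set is dense in $I$, because $I\subset\Sigma$, and (vi) holds on it. By Proposition \ref{prop:dini} and \eqref{eq:M}, $\Im M(y,t+i0)$ is positive definite with determinant $1/4$ on $U$. So the density is at least $1/\pi$ on $U$, and $U=I$ by continuity. In both cases Theorem \ref{thm:main} applies.

(b) The integral in (vi) is a lower semicontinuous function of $E$, by Fatou's lemma. It is infinite at the endpoints of the spectral gaps, which are dense in $\Sigma\cap I$. Hence it is infinite on a dense $G_\delta$ subset, on which (ii) and (iii) fail.
\end{proof}

\section{Conclusions and extensions}
Under Assumption \ref{ass}, the two hypotheses of \cite{AFJ} together amount to the boundedness of the solutions, and they are necessary for the LAP to hold at all phases. By Proposition \ref{prop:neighbours}, every regular frequency is a Lebesgue density point of the set of regular frequencies. This set carries no singular spectrum, since $M(y,E+i0)$ is finite on it.

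Theorem \ref{thm:main} concerns the whole family of phases. At a non-regular frequency of the spectrum, the LAP may still hold on a meagre set of phases, which we have not described. We have not treated the borderline $r=\mm(\delta)-1$. Nor have we treated quasiperiodic media of order larger than two: Proposition \ref{prop:almost} relies on \eqref{eq:cf}, which is specific to order two.

\appendix
\section{The smoothness threshold cannot be lowered}\label{app}
We prove Theorem \ref{thm:sharp} with a coboundary which is measurable but not continuous, as in Furstenberg's example \cite{Fur}. Since $r<\mm(\delta)-1$, we can choose $k_n\in\Z^2$ with $|k_n|$ increasing as fast as we wish and
\begin{equation}\label{eq:kn}
|k_n\cdot\theta|\,|k_n|^r\le2^{-n}.
\end{equation}
For Liouville $\delta$ we replace $r$ by $n$ here, and all the functions below are $C^\infty$. For a small $a>0$, set
\[
\psi_n(y)=\sum_{j=1}^n\frac aj\cos(2\pi k_j\cdot y),\qquad c_n=\psi_n(0),\qquad \phi=\pi+\lim_{n\to\infty}D\psi_n .
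\]
By \eqref{eq:kn}, $\phi-\pi$ and $D\phi$ are $O(a)$ in $C^r$. The $\psi_n$ converge in $L^2$ to a function of norm $O(a)$. The $c_n$ tend to infinity with increments tending to zero. Finally,
\[
\vartheta(x):=\int_0^x\phi(x'\theta)\,dx'=\pi x+\sum_{j\ge1}\frac aj\big(\cos(2\pi x\,k_j\cdot\theta)-1\big).
\]

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) Let $h=\exp(\frac18\cos2\pi y_2)$ and
\[
\mu_p=h^2/\phi,\qquad \rho_p=h^2\phi+h\,D(\phi^{-1}Dh).
\]
These functions are $C^r$. For $a=0$ we have
\begin{equation}\label{eq:a0}
h^{-2}\rho_p=\pi-\tfrac\pi2\cos2\pi y_2+\tfrac\pi{16}\sin^22\pi y_2 ,
\end{equation}
so they are positive for small $a$. Direct computation shows that $u(x)=e^{i\vartheta(x)}/h(x\theta)$ solves \eqref{eq:hom} for $E=1$ and $y=0$, with flux $1$. Hence (iv) holds.

Let $\rho^{(n)}$ be defined like $\rho_p$, with $\pi+D\psi_n$ in place of $\phi$, so that $\rho^{(n)}\to\rho_p$ uniformly. Put $f_n=h^{-2}\rho^{(n)}e^{2\pi iy_2+2i\psi_n}$. We choose the $k_n$ inductively, together with an increasing sequence $L_n\ge n$. Given $k_1,\dots,k_n$, unique ergodicity provides $L_n$ such that
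\[
\Big|\frac1L\int_0^Lf_n(x\theta)\,dx-\int_{\T^2}f_n\Big|\le\frac1n\quad\text{for }|L|\ge L_n/n .
\]
We then require $|k_{n+1}\cdot\theta|L_n\le2^{-n}$. It follows that $\vartheta(x)=\pi x+\psi_n(x\theta)-c_n+o(1)$, uniformly for $|x|\le nL_n$. For each $t\ne0$ we deduce
\[
\frac1{tL_n}\int_0^{tL_n}\rho_0u^2=e^{-2ic_n}\Theta+o(1),\qquad \frac1{tL_n}\int_0^{tL_n}\rho_0|u|^2=\Theta_0+o(1),
\]
where $\Theta=\lim\int f_n$ and $\Theta_0=\int h^{-2}\rho_p$. By \eqref{eq:a0}, $\Theta=-\pi/4+O(a)$ and $\Theta_0=33\pi/32+O(a)$, uniformly in the choices made. So $0<|\Theta|<\Theta_0$ for small $a$.

There are two subsequences along which $e^{-2ic_n}$ tends to $1$ and to $-1$ respectively. Along them, Lemma \ref{lem:average} applies with $\eps_n=1/L_n$ and two positive definite matrices $H$ which are not proportional. Therefore $M(0,1+i\eps)$ has two distinct limit points, and the LAP fails by Proposition \ref{prop:weyl}(b).

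(b) Take $\rho_p=1/\mu_p=\phi$. Then $m_\pm=i\sqrt z$, so the spectral measure has a positive analytic density on $(0,\infty)$. At the phase $0$ we have $u_+=e^{i\sqrt z\,\vartheta}$. If a fundamental eigenpair existed for some $\omega$ and some $\eps>0$, we would have $|u_+(n)|\asymp|\lambda_{0,\eps}|^n$. Since $\vartheta(x)/x\to\pi$, the function $\vartheta(x)-\pi x$ would then be bounded on $\R_+$. But for every $n$ it is at most $\psi_n(x\theta)-c_n$, whose mean value $-c_n$ tends to $-\infty$. So no frequency is regular.
\end{proof}

\end{document}
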